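\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathrm T}
\newcommand{\hit}{\mathsf t}
\newcommand{\e}{\varepsilon}
\newcommand{\kE}{\mathcal E}
\newcommand{\kF}{\mathcal F}
\newcommand{\kG}{\mathcal G}
\newcommand{\kN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Failure of the central limit theorem for the frog model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fluctuations of the first passage time $\T(0,nv)$ in the frog model on $\Z^d$. On $\Z$ the front is asymptotically Gaussian. For $d\ge2$, the known variance bound $O(n/\log n)$ excludes the diffusive scaling but not a Gaussian limit. We prove that the central limit theorem is false in the plane: in every direction of curvature of the limit shape (such directions always exist), no centering and no scaling gives a Gaussian limit. More generally, for every $d\ge2$ and every direction, either the fluctuations are smaller than every power of $n$, or the standardized passage time has a non-Gaussian subsequential limit. On the way we show that $\T(0,x)$ differs from the time constant by $O(|x|^{1/2-\kappa})$. The main tool is the insertion of a slab of new frogs, which gives one-sided bounds on a Doob martingale. No unproved property of the limit shape is used.
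\end{abstract}
\maketitle

\section{Introduction}

The frog model describes an infection that travels through a population at rest. Each site of $\Z^d$ holds one frog. The frog at the origin is awake and performs a simple random walk. Any other frog sleeps until its site is visited, and then starts a walk of its own. The basic observable is the time of the first visit to a distant site, and one asks for its law of large numbers, its large deviations and its central limit theorem.

The law of large numbers holds in all dimensions \cite{AMP,RS}. Can, Kubota and Nakajima determined the upper tail large deviations, for $d=1$ in \cite{CKN1} and for $d\ge2$ in \cite{CKN2}. The central limit theorem is known on $\Z$ (see \cite{CQR}, in continuous time), and its multi-dimensional version is left open in \cite[Section 1.2]{CKN1}. Here we show that it is false in the plane, and that for every $d\ge2$ it is false under any polynomial scaling.

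\subsection{The main results}
Let $(S^y_k)_{k\ge0}$, $y\in\Z^d$, be independent simple random walks with $S^y_0=y$. Let $\omega_y$ be the sequence of steps of $S^y$, and put $\hit(y,y')=\inf\{k:S^y_k=y'\}$. A \emph{chain} is a sequence $(y_0,\dots,y_k)$, $k\ge0$, of distinct sites. Its \emph{jumps} are the pairs $(y_{i-1},y_i)$, it \emph{uses} the frogs $y_0,\dots,y_{k-1}$, and its \emph{time} is $\sum_i\hit(y_{i-1},y_i)$. The first passage time $\T(y,y')$ is the least time of a chain from $y$ to $y'$, and a minimizing chain is a \emph{geodesic}. We extend $\T$ to $\R^d$ by taking integer parts. It satisfies the triangle inequality, and by \cite{AMP} there is a norm $\mu$ such that $\T(0,nv)/n\to\mu(v)$ almost surely and in $L^1$.

As in \cite{NP}, call $v\ne0$ a \emph{direction of curvature} if some Euclidean ball contains $\{\mu\le1\}$ and has $v/\mu(v)$ on its boundary. Such directions exist: take a point of $\{\mu\le1\}$ farthest from the origin. Write $\sigma_n^2=\Var\T(0,nv)$.

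\begin{theo}\label{t:plane}
Let $d=2$ and let $v$ be a direction of curvature. Then $\sigma_n^2\ge n^{1/4}$ for large $n$, and there are no sequences $a_n\in\R$, $b_n>0$ for which $(\T(0,nv)-a_n)/b_n$ converges in law to a standard normal variable.
\end{theo}

This follows from a dichotomy that holds in every dimension and direction.

\begin{theo}\label{t:main}
Let $d\ge2$ and $v\in\R^d\setminus\{0\}$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] $\E|\T(0,nv)-n\mu(v)|^q=O(n^\e)$ for all $q\ge1$ and $\e>0$.
\item[(b)] There are $\e>0$ and a subsequence along which $\sigma_n\ge n^\e$ and $(\T(0,nv)-n\mu(v))/\sigma_n$ converges, in law and with all moments, to a non-Gaussian variable of variance one.
\end{itemize}
In case {\rm(b)}, $\T(0,nv)$ satisfies no central limit theorem, whatever the centering and scaling.
\end{theo}

In particular, a central limit theorem in any direction would force $b_n\le n^{o(1)}$. One ingredient of the proof is a polynomial improvement on the diffusive bound.

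\begin{theo}\label{t:power}
For $d\ge2$ there is $\kappa>0$ such that $\E|\T(0,x)-\mu(x)|^q\le C_q\,\mu(x)^{(1/2-\kappa)q}$ for all $q\ge1$ and $x\in\Z^d$.
\end{theo}

\begin{rem}
We expect that (a) never occurs, but we exclude it only in the setting of Theorem~\ref{t:plane}. We do not identify the limit in (b), and $\kappa$ is not explicit. Outside Section~\ref{s:pivot}, the walks enter only through their independence, their bounded speed and Lemma~\ref{l:known}. The method therefore also suits first-passage percolation with i.i.d.\ weights in a compact subset of $(0,\infty)$, although we write it out only for frogs.
\end{rem}

\subsection{Related works}
For $d\ge2$, Kubota \cite{Kub} proved concentration at the diffusive scale up to logarithms. Can and Nakajima \cite{CN} obtained $\sigma_n^2=O(n/\log n)$ by the method of \cite{BKS}, and \cite{CKN2} records this as the current state of knowledge.

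Non-Gaussian limits are known for solvable directed models \cite{Joh}, while first-passage percolation in thin cylinders is Gaussian \cite{CD}. The closest work to ours is that of Basu, Sidoravicius and Sly on rotationally invariant planar first-passage percolation. They showed that random and nonrandom fluctuations have the same order \cite{BSS1}, and obtained a power saving in the variance \cite{BSS2}. As they do, we work at well-chosen scales and avoid logarithmic losses. Rotational invariance gives them a round limit shape, whereas the shape of the frog model is unknown.

Several of our tools are borrowed. Rearranging pieces of a geodesic goes back to Alexander \cite{Ale}, counting skeletons to Kesten \cite{Kes}, and averaging over endpoints to \cite{BKS}. The preprint \cite{OAI} measures paths against a supporting functional, counts disjoint witnesses, and rules out fast crossings by repeated trials. All three ideas appear in Section~\ref{s:short}. Lemma~\ref{l:peak} is a form of P\'olya's peak lemma, and Lemma~\ref{l:frame} is modelled on the caps and Macbeath regions of \cite{BL}. Parallel routes are used to improve tail bounds in \cite{Kes,GH}. Section~\ref{s:pivot} combines the strategy of \cite{NP} with a modification argument in the spirit of \cite{BK}.

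\subsection{Sketch of proof}\leavevmode

\noindent\textbf{Step 1: Scales and coordinates.} We select far points $x$ and fluctuation sizes $s$ such that, in directions close to $x$, fluctuations decay polynomially at smaller scales. We subtract a linear form from $\T$, divide by $s$, and measure space in a norm adapted to $\mu$ near $x$. In these units, geodesics and their costs are tight.

\smallskip\noindent\textbf{Step 2: The time constant can be attained.} With probability bounded away from zero, $\T$ exceeds $\mu$ by at most a small multiple of $s$. Hence a passage time that concentrates must concentrate at $\mu$.

\smallskip\noindent\textbf{Step 3: Slab insertion.} We reveal the frogs slab by slab. A slab can be regarded as inserted into an existing configuration, and it can be crossed in the direction $x$. This bounds the upward increments of the Doob martingale. In the limit the martingale is continuous, so its small increments are conditionally Gaussian. If the upper tails in direction $x$ are lighter than every Gaussian tail, the martingale is constant. By Step~2, all fluctuations near $x$ are then $o(s)$, contrary to Step~1.

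\smallskip\noindent\textbf{Conclusion.} Step 3 is used twice. If fluctuations were diffusive, parallel routes would produce such light tails. This proves Theorem~\ref{t:power}. The same contradiction arises if the variance along a given ray is $o(s^2)$, so there is a nondegenerate limit at scale $s$. If all such limits were Gaussian, subadditivity would force their variances to grow linearly, which Theorem~\ref{t:power} forbids.

\subsection{Organization of the paper}
Section~\ref{s:pre} collects preliminaries. Section~\ref{s:main} states five propositions and deduces the theorems from them. Sections~\ref{s:short}--\ref{s:pivot} prove the propositions, and the Appendix proves a martingale lemma. We use the following notation.
\begin{itemize}
\item $|\cdot|$ is the $\ell^1$-norm, so that $|z|\le\mu(z)\le C|z|$. The $L^q(\P)$-norm is $\|\cdot\|_q$.
\item $X(u,v)=\T(u,v)-\mu(v-u)$ and $U(z)=\E X(0,z)_+$.
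\item $\Delta(x,y)=\mu(x+y)+\mu(x-y)-2\mu(x)$. It is convex in $y$, and $2\mu(y)\le2\mu(x)+\Delta(x,y)$.
\item $\gamma(u,v)$ is a geodesic chosen by a fixed translation covariant rule.
\item $c$ and $C$ are positive constants that may change from line to line.
\end{itemize}

\section{Preliminaries}\label{s:pre}

\subsection{Some general tools}
Events $A_1,\dots,A_k$ \emph{occur disjointly} if there are disjoint sets of frogs such that the walks in the $i$th set guarantee $A_i$. By the BKR inequality \cite{Rei}, this has probability at most $\prod_i\P(A_i)$. We apply it only to events that depend on finitely many steps of finitely many frogs.

\begin{lem}\label{l:round}
Let $\zeta_1,\dots,\zeta_k\in\R^d$, $c_1,\dots,c_k\in\R$ and $\lambda\in[0,1]$. There is a set $I$ of at most $\lambda k+d+1$ indices such that, for every norm,
\[
\sum_{i\in I}c_i\le\lambda\sum_{i\le k}c_i,\qquad
\Big\|\sum_{i\in I}\zeta_i-\lambda\sum_{i\le k}\zeta_i\Big\|\le(d+1)\max_i\|\zeta_i\|.
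\]
\end{lem}
\begin{proof}
Minimize $\sum a_ic_i$ over the polytope $\{a\in[0,1]^k:\sum a_i(\zeta_i,1)=\lambda\sum(\zeta_i,1)\}$. A minimizing vertex has at most $d+1$ fractional coordinates. Round each of them up if $c_i<0$, and down otherwise.
\end{proof}

\begin{lem}\label{l:peak}
Let $S:[1,\infty)\to[1,\infty)$ be locally bounded, with $\chi=\limsup_{t\to\infty}\log S(t)/\log t\in(0,\infty)$. There are $n_j\to\infty$, called \emph{peaks}, and $\e_j\to0$ such that
\begin{equation}\label{e:peak}
S(tn_j)\le2\max(t^{\chi-\e_j},t^{\chi+\e_j})\,S(n_j)\qquad\text{for all }t\ge1/n_j .
\end{equation}
In particular, $S(n_j)\ge n_j^{\chi-\e_j}/2$.
\end{lem}
\begin{proof}
Given $\e>0$, take a large $m$ with $S(m)\ge m^{\chi-\e/2}$. The function $G(t)=S(t)t^{-\chi}e^{-\e|\log(t/m)|}$ is bounded. Any $n$ with $G(n)\ge\frac12\sup G$ satisfies \eqref{e:peak} with $\e$ in place of $\e_j$. Moreover $G(n)\ge m^{-\e/2}/2$, while $G=O(m^{-\e})$ on bounded sets. So $n\to\infty$ as $m\to\infty$.
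\end{proof}

\begin{lem}\label{l:frame}
For $x\in\R^d$ and $s>0$, there are a linear form $\ell\le\mu$ and a norm $\|\cdot\|$ with unit ball $B$ such that $N=(\mu-\ell)/s$ satisfies $N\ge\|\cdot\|$ on $\R^d$ and $N\le d+1$ on $x+B$.
\end{lem}
\begin{proof}
Consider $\log\int e^{-N(z)}dz-\ell(x)/s$ on the bounded open set of forms $\ell$ that are smaller than $\mu$ off the origin. By Fatou's lemma it tends to infinity at the boundary. At a minimum point, $x$ is the barycenter of $e^{-N(z)}dz$. Let $\mathcal C=\{N\le1\}$. Since $e^{-N(z)}=\int_0^\infty e^{-t}\one\{z\in t\mathcal C\}dt$, the centroid of $\mathcal C$ is $b=x/(d+1)$. Minkowski's centroid inclusion $b-\mathcal C\subset d(\mathcal C-b)$ reads $x-\mathcal C\subset d\,\mathcal C$. Thus $B=\mathcal C-\mathcal C$ satisfies $\mathcal C\subset B$ and $x+B\subset(d+1)\mathcal C$.
\end{proof}

\subsection{Some rough estimates for the frog model}
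From now on $d\ge2$. The following estimates are taken from \cite[Lemmas 2.1, 2.2 and 2.4]{CN}. The first two are due to Kubota \cite{Kub}.

\begin{lem}\label{l:known}
There are $C,c>0$ such that, for $y,y'\in\Z^d$, $n=|y-y'|$, $t\ge Cn$ and $m\ge1$,
\begin{gather*}
\P(\T(y,y')\ge t)\le Ce^{-t^c},\qquad \P\big(|\T(y,y')-\E\T(y,y')|\ge n^{3/5}\big)\le Ce^{-n^c},\\
\P(\T(y,y')=\hit(y,y')=m)\le Ce^{-m^c}.
\end{gather*}
\end{lem}

Thus moving an endpoint by a bounded distance changes $\T$ by an amount bounded in every $L^q$. We use this without comment when taking integer parts. Subadditivity gives $\E\T(0,z)\ge\mu(z)$ on $\Z^d$, so $\E|X(0,z)|\le2U(z)+C$. For a large constant $C_1$, put
\[
\hat X(u,v)=X(u,v)_+\one\{\T(u,v)\le C_1(|v-u|+1)\}.
\]
This variable depends only on the frogs within distance $C_1(|v-u|+1)$ of $\lfloor u\rfloor$, and $\|X_+-\hat X\|_q\le C_q$.

\begin{lem}\label{l:rough}
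We have $U(z)\le C(1+|z|^{4/5})$. Moreover, for $\alpha>0$ there are events $\kE_r$, with $\P(\kE_r^c)=O(r^{-q})$ for every $q$, on which
\[
|X(u,v)|\le C(|v-u|^{4/5}+r^{\alpha/2})\qquad\text{whenever }|u|,|v|\le r^7,
\]
and every jump of a geodesic from a site $y$ with $|y|\le r^7$ takes time at most $r^{\alpha/2}$.
\end{lem}
\begin{proof}
Let $h(z)=\E\T(0,z)$. By Lemma~\ref{l:known} and union bounds, it suffices to show that $h(z)\le\mu(z)+C|z|^{4/5}$ on $\Z^d$. Let $n=|z|$ be large. With positive probability, $\T(0,2z)\le Cn$, the jumps of $\gamma(0,2z)$ take time at most $n^{4/5}$, and $|\T(u,v)-h(v-u)|\le Cn^{3/5}$ for all sites $u,v$ of this geodesic. Cut it into at most $Cn^{1/5}$ pieces of time at most $2n^{4/5}$. Their displacements $\zeta_i$ satisfy $\sum h(\zeta_i)\le h(2z)+Cn^{4/5}$. Lemma~\ref{l:round} with $\lambda=1/2$ and the subadditivity of $h$ give $h(z)\le h(2z)/2+Cn^{4/5}$. Now iterate.
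\end{proof}

\subsection{Admissible scales}
Fix $\alpha\in(0,1/2)$ and $C_0\ge1$. A sequence $(x,s)=(x_j,s_j)$ in $\R^d\times(0,\infty)$ is \emph{admissible} if $r=\mu(x)\to\infty$ and, for large $j$,
\begin{equation}\label{e:adm}
r^\alpha\le s\le r^{5/6},\qquad U(t(x+y))\le C_0\,s\,t^\alpha\quad\text{whenever }1/r\le t\le1\text{ and }\Delta(x,2y)\le s.
\end{equation}
We drop the index $j$. Statements are meant for large $j$, and $o(1)$ refers to $j\to\infty$ with the other parameters fixed. Constants depend on the sequence only through $\alpha$ and $C_0$.

Take $\ell,N,\|\cdot\|,B$ from Lemma~\ref{l:frame}, and put
\[
R(u,v)=\frac{\T(u,v)-\ell(v-u)}s=N(v-u)+\frac{X(u,v)}s,\qquad \tau=\frac{\ell}{\ell(x)},\qquad \rho=\frac1{32(d+1)}.
\]
Then $R$ satisfies the triangle inequality. The \emph{cost} of a chain from $u$ to $v$ is $(\text{time}-\ell(v-u))/s$. Costs are additive and may be negative. The identity
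\begin{equation}\label{e:par}
N(z+y)+N(z-y)=2N(z)+\Delta(z,y)/s
\end{equation}
shows that $\Delta(x,y)\le2(d+1)s$ on $B$. By convexity, $\Delta(x,2y)\le s$ on $8\rho B$. We also get
\[
\ell(x)\sim r,\qquad\|x\|\le d+1,\qquad \mu(y)\le2r\|y\|,\qquad\|y\|\le2\mu(y)/s,\qquad|\tau(y)|\le C|y|/r .
\]
In particular, a jump of time at most $r^{\alpha/2}$ has norm $o(1)$ and cost $o(1)$.

\begin{lem}\label{l:upper}
{\rm(i)} If $\Delta(x,2y)\le s$, $t\in[0,1]$ and $u\in\R^d$, then $\|X(u,u+t(x+y))_+\|_q\le C_qs(t+1/r)^\alpha$. In particular,
\begin{equation}\label{e:up}
\|R(u,u+t(x+y))_+\|_q\le C_q(t+1/r)^\alpha\qquad\text{for }\|y\|\le8\rho .
\end{equation}
{\rm(ii)} Fix $L\ge1$ and let $W_\theta=\sup\{R(u,u+\theta(x+y)):\|u\|\le2L,\ \|y\|\le\rho\}$. If $\theta>0$ is small, then $\P(W_\theta>\theta^{\alpha/2})\le\theta^{7d}$.
\end{lem}
\begin{proof}
We may take $q>4d/\alpha$.

(i) Let $z=x+y$, so that $\mu(z)\le2r$. The case $t<1/r$ is trivial because $sr^{-\alpha}\ge1$. Let $H<\infty$ be the supremum of $\|X(u,u+tz)_+\|_q/(st^\alpha)$ over $u$ and $t\in[1/r,1]$. Fix an integer $K$. If $t\mu(z)\le2K$, the ratio is at most $C_qK$. Otherwise $t/K\ge1/r$, and we cut the segment into $K$ equal parts. The corresponding variables $\hat X$ split into a bounded number of independent families. Rosenthal's inequality and \eqref{e:adm} give
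\[
\|X(u,u+tz)_+\|_q\le C_q(K+K^{1/q}H)\,s(t/K)^\alpha .
\]
Hence $H\le C_qK+C_qK^{1/q-\alpha}H$. Taking $K$ large bounds $H$.

(ii) Fix $w$ and put $t=\theta/2$. For $y\in2\rho B$, let $y_k$ be a nearest point in a $2\rho4^{-k}$-net of $2\rho B$ of size at most $C4^{dk}$, with $y_0=0$. Put $w_k=w-t(x+y_k)+2^{-k}tx$. Then $w_0=w$, and $w_k-w_{k+1}=2^{-k-1}t(x+y')$ with $\|y'\|\le8\rho$. Stop when $2^{-k}tr\in[1,2)$. At that point $w_k$ is at bounded $\ell^1$-distance from $w-t(x+y)$. By \eqref{e:up},
\[
\Big\|\sup_{\|y\|\le2\rho}R(w-t(x+y),w)_+\Big\|_q\le C_q\sum_{k\ge0}4^{2dk/q}(2^{-k}\theta)^\alpha+C_qr^{d/q}/s\le C_q\theta^\alpha .
\]
The same bound holds for $R(w,w+t(x+y))$. Route each pair in the definition of $W_\theta$ through a point $w$ of a $\rho\theta/2$-net nearest to its midpoint. This gives $\|(W_\theta)_+\|_q\le C_q(L/\theta)^{d/q}\theta^\alpha$. Apply Markov's inequality with $q$ large.
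\end{proof}

Given $L$ and a small $\theta$, we fix a set $\kN\subset\Z^d\cap2LB$ of size at most $C(L/\theta)^d$, and for each $u\in LB$ two points
\begin{equation}\label{e:net}
u^\pm\in\kN\quad\text{with}\quad\|u^\pm-(u\pm\theta x)\|\le\rho\theta/2 .
\end{equation}
Then $R(u^-,u)\le W_\theta$ and $R(u,u^+)\le W_\theta$. We also put $g=\lfloor r^{-1/10}x\rfloor$. By \eqref{e:up} and a union bound,
\begin{equation}\label{e:gap}
\max_{u\in\Z^d,\,|u|\le r^2}R(u,u+g)_+\to0\quad\text{in probability.}
\end{equation}

\begin{lem}\label{l:concat}
Fix $A\ge1$ and $\e>0$.

{\rm(i)} On $\kE_r$, if $|p|,|p'|\le Ar$ and $R(p,p')\le A$, then every subchain of $\gamma(p,p')$ has cost at most $C_Ar^{5/6}/s$, and $\gamma(p,p')$ lies in the slab $\{\tau(p)-C_Ar^{-1/6}\le\tau\le\tau(p')+C_Ar^{-1/6}\}$.

{\rm(ii)} If $k\le A$, $\zeta_i\in\Z^d$, $|\zeta_i|\le Ar$ and $c_i\le A$, then
\[
\P\Big(R\Big(0,\sum_{i\le k}(\zeta_i+g)\Big)\le\sum_{i\le k}c_i+\e\Big)\ge\prod_{i\le k}\P(R(0,\zeta_i)\le c_i)-o(1).
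\]
\end{lem}
\begin{proof}
(i) The geodesic has time $O(r)$. Since $N\ge0$, each subchain has cost at least $-C_Ar^{4/5}/s$, and the upper bound follows by additivity. Times are nonnegative, so $\ell$ decreases by at most $C_Ar^{5/6}$ along any subchain.

(ii) We may assume that all factors are positive, so that $\tau(\zeta_i)\ge-C_Ar^{-1/6}$. Let $p_i=\sum_{m<i}(\zeta_m+g)$. On $\kE_r$, the event $R(p_i,p_i+\zeta_i)\le c_i$ holds exactly when it is realized by a chain in the slab given by (i). These slabs are disjoint because $\tau(g)\sim r^{-1/10}$. Use independence and \eqref{e:gap}.
\end{proof}

\section{Non-Gaussian fluctuations: Proof of the main theorems}\label{s:main}

The first three propositions concern an arbitrary admissible sequence. They correspond to Steps~1--3 of the sketch.

\begin{prop}\label{p:tight}
For $A\ge1$ there is $k_0$ such that the following holds for $|p|,|p'|\le Ar$ and $k\ge k_0$. On $\kE_r\cap\{R(p,p')\le A\}$, outside an event of probability at most $2^{1-k}$, the geodesic $\gamma(p,p')$ lies in $p+3kB$ and all its subchains have cost in $[-4k,4k]$. Consequently, $\|X(0,tx)\|_q\le C_{A,q}\,s$ for $0\le t\le A$.
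\end{prop}

\begin{prop}\label{p:attain}
If $z=z_j$ satisfies $N(z)=O(1)$ and $\eta\in(0,1)$, then
\[
\liminf_{j\to\infty}\P\big(R(0,z+\eta x)\le N(z)+C\eta^\alpha\big)>0 ,
\]
where $C$ depends on neither $z$ nor $\eta$.
\end{prop}

\begin{prop}\label{p:rigid}
Suppose that there are finite constants $c_q=o(\sqrt q)$ such that, for all integers $q\ge1$ and all $\theta\in(0,1]$,
\begin{equation}\label{e:light}
\limsup_{j\to\infty}\ \sup_{0\le t\le\theta}\|X(0,tx)_+\|_q/s\le c_q\sqrt\theta .
\end{equation}
Then $U(x+y)=o(s)$ for every sequence $y=y_j$ with $\Delta(x,2y)\le s$.
\end{prop}

Let $\bar U(t)=1\vee\sup_{\mu(z)\le t}U(z)$ and $\chi=\limsup_{t\to\infty}\log\bar U(t)/\log t$. Lemma~\ref{l:rough} gives $\chi\le4/5$. Suppose that $\chi\ge1/2$, and let $n_j$ be peaks of $\bar U$. Then \eqref{e:peak} shows that
\begin{equation}\label{e:alladm}
\big(z_j,\sqrt\lambda\,\bar U(n_j)\big)\ \text{ is admissible whenever }\ \mu(z_j)/n_j\to\lambda\in(0,1],
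\end{equation}
with $\alpha=1/4$ and an absolute constant $C_0$. The next proposition is where we need a second dimension.

\begin{prop}\label{p:light}
Suppose that $\chi\ge1/2$, and let $n_j$ be peaks of $\bar U$. Then
\[
c_q:=\sup_{0<\lambda\le1}\ \limsup_{j\to\infty}\ \sup_{\mu(z)\le\lambda n_j}\frac{\|X(0,z)_+\|_q}{\sqrt\lambda\,\bar U(n_j)}
\]
is finite, and $c_q=o(\sqrt q)$ as $q\to\infty$.
\end{prop}

\begin{prop}\label{p:lower}
Let $d=2$ and $\e>0$, and let $x\in\Z^2$ with $|x|$ large. If a finite set $D\subset\Z^2$ contains all geodesics from $0$ to $x$ with probability at least $1/2$, then $\Var\T(0,x)\ge|x|^{2-\e}/\#D$.
\end{prop}

\begin{proof}[\bf Proof of Theorem~\ref{t:power}]
Suppose that $\chi\ge1/2$. Choose $x_j$ with $\mu(x_j)\le n_j$ and $U(x_j)\ge\bar U(n_j)/2$. By \eqref{e:peak}, $\mu(x_j)/n_j\to\lambda>0$ along a subsequence. The sequence $(x_j,\sqrt\lambda\,\bar U(n_j))$ is admissible, and it satisfies \eqref{e:light} by Proposition~\ref{p:light}. Proposition~\ref{p:rigid} with $y=0$ gives $U(x_j)=o(\bar U(n_j))$, a contradiction.

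So we can fix $\alpha\in(\chi,1/2)$. Every sequence $(x_j,\mu(x_j)^\alpha)$ with $|x_j|\to\infty$ is then admissible. Proposition~\ref{p:tight} gives the theorem with $\kappa=1/2-\alpha$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:main}]
Bounded shifts of the endpoint are harmless, so we may assume that $\mu(v)=1$ and let $n$ be real. For $t\ge1$ define
\[
S(t)=1\vee\sup\{U(tv+y):y\in\R^d,\ \Delta(tv,2y)\le U(tv+y)\}.
\]
Then
\begin{equation}\label{e:S}
U(tv+y)\le\max\{S(t),\Delta(tv,2y)\}\qquad\text{for all }y .
\end{equation}
Since $\Delta(tv,2y)\ge4\mu(y)-2t$ and $U$ is sublinear, only $y$ with $\mu(y)\le Ct$ enter the supremum. Hence $S(t)\le\bar U(Ct)$, and $\chi_v:=\limsup\log S(t)/\log t\le\chi<1/2$.

If $\chi_v=0$, then \eqref{e:S} shows that $(nv,n^\alpha)$ is admissible for every $\alpha\in(0,1/2)$. Proposition~\ref{p:tight} then gives (a).

Now let $\chi_v>0$. Take peaks $n_j$ of $S$, and put $x=n_jv$ and $s=S(n_j)$. By \eqref{e:peak} and \eqref{e:S}, this sequence is admissible with $\alpha=\chi_v/2$. We claim that
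\begin{equation}\label{e:nondeg}
\limsup_{j\to\infty}\Var\T(0,tx)/s^2>0\qquad\text{for some }t\in(0,1].
\end{equation}
Suppose not. Proposition~\ref{p:attain} with $z=(t-\eta)x$ shows that $X(0,tx)\le C\eta^\alpha s$ with probability bounded below. Since the variance is $o(s^2)$ and $\eta$ is arbitrary, $X(0,tx)_+/s\to0$ in probability. By Lemma~\ref{l:upper}(i), the convergence holds in every $L^q$. It is uniform in $t\le1$, because $X(0,t'x)\le X(0,tx)+X(tx,t'x)$ for $t<t'$. Thus \eqref{e:light} holds with $c_q=0$. But the definition of $S$ provides $y$ with $\Delta(x,2y)\le s$ and $U(x+y)\ge s/2$. This contradicts Proposition~\ref{p:rigid} and proves \eqref{e:nondeg}.

Fix $t$ as in \eqref{e:nondeg}. Let $z_1=\lfloor tx\rfloor$ and $z_k=k(z_1+g)$ for $k\ge2$. Each $z_k$ is at bounded distance from the ray $\R_+v$. By Proposition~\ref{p:tight}, along a subsequence, each $X(0,z_k)/s$ converges in law and with all moments to a variable $Y_k$, and $\Var Y_1>0$. By \eqref{e:peak} and Lemma~\ref{l:concat}(ii), respectively,
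\[
\E|Y_k|\le Ck^{\chi_v},\qquad \P(Y_k\le-k\lambda)\ge\P(Y_1<-\lambda)^k\quad(\lambda>0).
\]
Suppose that $Y_1$ is Gaussian. Then each $Y_k$ is unbounded below, hence nondegenerate. If $Y_k$ is Gaussian too, letting $\lambda\to\infty$ gives $\Var Y_k\ge k\Var Y_1$, and so $\E|Y_k|\ge c\sqrt k$. This is impossible for large $k$.

Therefore some $Y_k$ is nondegenerate and non-Gaussian. As $s\ge r^\alpha$, this proves (b). The alternatives exclude each other, and the last assertion follows from the convergence of types theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t:plane}]
Let $\ell_0$ be the linear form equal to $1$ on the tangent line, at $v/\mu(v)$, of the ball in the definition of a direction of curvature. Then $\mu(y)-\ell_0(y)\ge c\operatorname{dist}(y,\R v)^2/|y|$. With probability tending to one, all geodesics from $0$ to $nv$ stay within distance $Cn$ of the origin, and by Theorem~\ref{t:power} we have $|X|\le n^{(1-\kappa)/2}$ for all pairs of sites in this region. Each site $y$ of such a geodesic then satisfies
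\[
\mu(y)-\ell_0(y)\le\mu(y)+\mu(nv-y)-\mu(nv)\le Cn^{(1-\kappa)/2}.
\]
So Proposition~\ref{p:lower} applies with $\#D\le Cn^{(7-\kappa)/4}$, and $\sigma_n^2\ge n^{1/4}$ for large $n$. This excludes alternative (a) of Theorem~\ref{t:main}.
\end{proof}

\section{Coarse graining: Proofs of Propositions~\ref{p:tight} and \ref{p:attain}}\label{s:short}

\subsection{Short chains}
A chain is \emph{$\delta$-short} if its time is at most $\delta r$ and each jump takes time at most $r^{\alpha/2}$. Admissibility says nothing about directions far from $x$. The next lemma fills this gap: whatever a short chain achieves can be imitated in most configurations.

\begin{lem}\label{l:short}
For $L\ge1$ and $\e>0$ there are $0<\delta\le\vartheta\le\e$ and events $\kG$ with $\P(\kG)\ge1-\e$ such that the following holds. If some configuration in $\kG$ has a $\delta$-short chain in $LB$ from $u$ to $v$ with cost $b$, then
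\begin{itemize}
\item[(i)] $R(u,v+\vartheta x)\le b+\e$ in every configuration of $\kG$;
\item[(ii)] $b\ge\|v-u\|-\e$.
\end{itemize}
\end{lem}
\begin{proof}
We choose $\theta$ small, put $\vartheta=9\theta$, and then choose $\delta\le\theta$ small. For $\zeta\in\Z^d$, let $Q(\zeta)$ be a $(1-\theta^{6d})$-quantile of $R(0,\zeta)$. With the notation \eqref{e:net}, call a $\delta$-short chain in $LB$ from $u$ to $v$ \emph{exceptional} if its cost is less than $Q(v^+-u^-)-2\theta^{\alpha/2}$. By Lemma~\ref{l:upper}(ii), a one-point chain is not exceptional.

\smallskip\noindent\emph{Step 1: Exceptional chains in a thin slab.} There are $CL/\delta$ slabs of $\tau$-width $C\delta$ such that every $\delta$-short chain in $LB$ lies in one of them. Fix one of these slabs and $h,h'\in\kN$. Let $A$ be the event that the slab contains an exceptional chain with $u^-=h$ and $v^+=h'$. The translates of $A$ by $\lfloor C'i\delta x\rfloor$, $0\le i<m=\lfloor c\theta/\delta\rfloor$, are independent if $C'$ is large. If $c$ is small, the translation vectors have norm at most $\rho\theta/2$. So if one of the translates occurs and $W_\theta\le\theta^{\alpha/2}$, then $R(h,h')<Q(h'-h)$. Hence
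\[
(1-\P(A))^m\ge\theta^{6d}-\theta^{7d},
\]
and $\P(A)\le C_\theta\delta$. Sum over $h,h'$ and apply the BKR inequality. The probability that some slab contains two exceptional chains using disjoint frogs is at most $C_{L,\theta}\,\delta^{-1}\delta^2$.

Let $\kG$ be the event that there is no such slab, that $W_\theta\vee W_{4\theta}\le(4\theta)^{\alpha/2}$, and that $R(h,h+\zeta)\le Q(\zeta)$ for all $h\in\kN+\kN-\kN$ and $\zeta\in\kN-\kN$. Then $\P(\kG^c)\le C_{L,\theta}\,\delta+C_L\theta^d\le\e$.

\smallskip\noindent\emph{Step 2: Proof of {\rm(i)}.} Consider the given chain. If it has an exceptional initial segment, let $w$ be the end of the shortest one, and let $w'$ be the site before $w$. Otherwise put $w=w'=v$. The segment from $u$ to $w'$ is not exceptional. Neither is the segment from $w$ to $v$, by the definition of $\kG$. So $\zeta_1=(w')^+-u^-$ and $\zeta_2=v^+-w^-$ satisfy
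\begin{equation}\label{e:split}
b\ge Q(\zeta_1)+Q(\zeta_2)-5\theta^{\alpha/2},\qquad
\|\zeta_1+\zeta_2-(v-u)-4\theta x\|\le3\rho\theta,\qquad|\tau(\zeta_i)|\le C\theta .
\end{equation}
In any configuration of $\kG$, travel from $u$ through $u^+$, $u^++\zeta_1$ and $u^++\zeta_1+\zeta_2$ to $v+9\theta x$. This gives
\[
R(u,v+9\theta x)\le W_\theta+Q(\zeta_1)+Q(\zeta_2)+W_{4\theta}\le b+\e .
\]

\smallskip\noindent\emph{Step 3: Proof of {\rm(ii)}.} By \eqref{e:split}, it suffices to show that $Q(\zeta)\ge\|\zeta\|-C\theta^\alpha$ for $\zeta=\zeta_1,\zeta_2$. We may assume that $Q(\zeta)\le\|\zeta\|\le4L$. Let $\xi=\lfloor\theta x\rfloor$, and put
\[
A(h)=\{R(h,h+\zeta)\le Q(\zeta)\},\qquad Y(h)=N(\xi)+\hat X(h,h+\xi)/s .
\]
Both involve only chains of time at most $C\theta r$. So there is an integer $m$, independent of $\theta$, such that both are determined by the frogs with $|\tau-\tau(h)|\le m\theta$, and $|\tau(\zeta)|\le m\theta$. Define
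\[
h_0=0,\qquad h_{i+1}=h_i+\zeta\one_{A(h_i)}+5m\xi,\qquad
G_i=\sum_{k=0}^{5m-1}\big(Y(h_i+k\xi)+Y(h_i+\zeta+k\xi)\big).
\]
Given $h_0,\dots,h_i$, the event $A(h_i)$ and the variable $G_i$ depend only on frogs that have not been examined. So the events $A(h_i)$ are independent, each has probability at least $3/4$, and $\E G_i\le C\theta^\alpha$.

Let $n=\lfloor r^5\rfloor$, and let $K$ count the $i<n$ for which $A(h_i)$ occurs. With positive probability, $\kE_r$ holds, $K\ge n/2$ and $\sum_{i<n}G_i\le Cn\theta^\alpha$. Then $|X(0,h_n)|=O(r^{24/5})=o(n)$, and
\[
K\|\zeta\|-Cn\theta\le\|h_n\|\le N(h_n)\le R(0,h_n)+o(n)\le KQ(\zeta)+Cn\theta^\alpha+o(n).
\]
Dividing by $K$ completes the proof.
\end{proof}

\subsection{Counting pieces}
Given $\beta\in(0,1]$ and $\delta>0$, cut $\gamma(p,p')$, where $|p|,|p'|=O(r^6)$, into \emph{pieces}. A piece is stopped at the first site where one of the following happens:
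\begin{itemize}
\item its time is at least $\delta r/2$;
\item its displacement has norm at least $\beta$;
\item its cost has absolute value at least $1$.
\end{itemize}
The last piece may be incomplete. On $\kE_r$, each piece is $\delta$-short, stays within $\|\cdot\|$-distance $2\beta$ of its start, and has all its initial costs in $[-2,2]$.

Fix a maximal $1$-separated subset of $(\Z^d,\|\cdot\|)$. The \emph{center} of a piece is a point of this set nearest to its start. After translating its center to the origin, the piece lies in $3B$. Now consider a property of chains that is determined by their endpoints and cost, and call a piece \emph{bad} if its translate has the property. Suppose that
\begin{equation}\label{e:rare}
\P(\text{some $\delta$-short chain in $3B$ has the property})\le(4\cdot9^d)^{-1/\e}.
\end{equation}
Consecutive centers are within distance $4$, so there are at most $9^{dk}$ sequences of $k$ centers. There are at most $2^k$ choices for the set of bad indices, and distinct pieces use disjoint frogs. The BKR inequality therefore gives
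\begin{equation}\label{e:peierls}
\P\big(\kE_r,\ \gamma(p,p')\text{ has exactly $k$ pieces, and at least $\e k$ are bad}\big)\le2^{-k}.
\end{equation}

We first apply this with $\e=\beta/12$ to the property ``cost $<\|\text{displacement}\|-\beta/2$''. By Lemma~\ref{l:short}(ii), we can fix $\delta=\delta(\beta)$ so that \eqref{e:rare} holds. A complete piece that is neither bad nor stopped by the time condition has cost at least $\beta/2$. At most $2\T(p,p')/(\delta r)$ pieces are stopped by the time condition, and every piece has cost at least $-2$. Hence, if fewer than $\e k$ of the $k$ pieces are bad, then
\begin{equation}\label{e:count}
\beta k/4\le R(p,p')+4+6\T(p,p')/(\delta r).
\end{equation}

\begin{proof}[\bf Proof of Proposition~\ref{p:tight}]
Take $\beta=1$. If $R(p,p')\le A$, the right side of \eqref{e:count} is bounded in terms of $A$. For $k\ge k_0(A)$, \eqref{e:peierls} then shows that there are at most $k$ pieces, outside an event of probability at most $2^{1-k}$. This proves the first assertion. It also bounds the moments of $X(0,tx)_-/s$, because $X(0,tx)\ge-Ar$ on $\kE_r^c$. The positive part is bounded by Lemma~\ref{l:upper}(i) and the triangle inequality.
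\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:attain}]
Take $\beta=\rho\eta/(3d+4)$, $\delta=\delta(\beta)$ and $n=\lfloor r^5\rfloor$, and cut $\gamma(0,nz)$ into pieces. On $\kE_r$ we have $R(0,nz)\le nN(z)+o(n)$ and $\T(0,nz)=O(nr)$. By \eqref{e:peierls} and \eqref{e:count}, there is $\Lambda\ge1$, independent of $j$, such that with probability $1-o(1)$ there are at most $\Lambda n$ pieces.

Let $\e'=\beta/(10\Lambda)$. For a small $\theta$, let $Q'(\zeta)$ be a $\theta^{3d}$-quantile of $R(0,\zeta)$. Using \eqref{e:net} with $L=3$, consider a second property of a chain from $u$ to $v$: its cost is less than $Q'(v^+-u^-)-2\theta^{\alpha/2}$. Such a chain exists in $3B$ with probability at most $\theta^{7d}+(\#\kN)^2\theta^{3d}$. So \eqref{e:rare} holds with $\e'$ if $\theta$ is small. By \eqref{e:peierls}, we can fix one configuration in $\kE_r$ that has at most $\Lambda n$ pieces, of which at most $\e'\Lambda n+4$ are bad in this second sense.

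To each remaining piece, translated into $3B$, attach $\zeta_i=v^+-u^-$ and $c_i=Q'(\zeta_i)$. If $\theta$ is small enough, these deterministic data satisfy
\[
\|\zeta_i\|\le3\beta,\qquad c_i\le3,\qquad\sum_ic_i\le n(N(z)+\beta),\qquad\Big\|\sum_i\zeta_i-nz\Big\|\le n\beta .
\]
Lemma~\ref{l:round} with $\lambda=1/n$ gives a set $I$ of at most $\Lambda+d+1$ indices with $\sum_Ic_i\le N(z)+\beta$ and $\|\sum_I\zeta_i-z\|\le\rho\eta$. The vector
\[
\zeta_0=\lfloor z+\eta x\rfloor-g-\sum_{i\in I}(\zeta_i+g)
\]
lies in $\eta(x+2\rho B)$, so $\P(R(0,\zeta_0)\le C\eta^\alpha)\ge1/2$ by \eqref{e:up}. Also $\P(R(0,\zeta_i)\le c_i)\ge\theta^{3d}$ for $i\in I$. Lemma~\ref{l:concat}(ii) completes the proof.
\end{proof}

\section{Slab insertion: Proof of Proposition~\ref{p:rigid}}\label{s:slab}

The following lemma is proved in the Appendix.

\begin{lem}\label{l:mart}
Let $(M_t)$ be a bounded martingale indexed by the dyadic rationals in $[-t_0,t_0]$, where $t_0$ is an integer. Suppose that
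\begin{itemize}
\item[(i)] $\|(M_{t+\theta}-M_t)_+\|_q\le c_q\sqrt\theta+C\theta$ for all $t$, all $\theta\le1$ and all integers $q\ge1$, with finite $c_q=o(\sqrt q)$;
\item[(ii)] $\sup_{0\le t'-t\le\delta}(M_t-M_{t'})\to0$ in probability as $\delta\to0$.
\end{itemize}
Then $M_{t_0}=M_{-t_0}$ almost surely.
\end{lem}

Let $z=z_j$ satisfy $\|z\|=O(1)$. Fix $A\ge1$ and a smooth, compactly supported probability density $\varphi$ on $\R^2$. Put $F(b)=\max(-A,\min(b,A))$ and
\begin{equation}\label{e:f}
f=\iint\varphi(a,a')\,F\big(R(ax,z+a'x)\big)\,da\,da' .
\end{equation}

\begin{lem}\label{l:conc}
If \eqref{e:light} holds, then $\Var f\to0$.
\end{lem}
\begin{proof}
In this proof, constants may depend on $A$, $\varphi$ and $\sup_j\|z\|$. Let $\kF_t=\sigma(\omega_y:\tau(y)<t)$ and $M_t=\E[f\mid\kF_t]$. Only chains of time $O(r)$ affect $f$. So $M_{-t_0}=\E f$ and $M_{t_0}=f$ for a fixed integer $t_0$. From any subsequence we can extract a further one along which $(M_t)_{t\text{ dyadic}}$ converges in finite-dimensional laws. The limit is a bounded martingale, and it suffices to check the hypotheses of Lemma~\ref{l:mart} for it.

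\smallskip\noindent\emph{Step 1: The surgery.} Fix $t$, $\theta\in(0,1]$ and $\delta\in[0,\theta]$. Choose $w\in\Z^d$ with $|w-\theta x|\le C$ and $\tau(w)\ge\theta$. Let $\omega'$ be an independent copy of $\omega$, and define
\[
\tilde\omega_y=\begin{cases}\omega_y&\text{if }\tau(y)<t,\\ \omega_{y-w}&\text{if }\tau(y-w)\ge t+\delta,\\ \omega'_y&\text{otherwise.}\end{cases}
\]
Thus a slab of width $\delta$ is replaced by a new slab of width about $\delta+\theta$. The configuration $\tilde\omega$ has the same law as $\omega$, and we write $\tilde R$ for its costs.

Call the pair $p=ax$, $p'=z+a'x$ \emph{regular} if neither $\tau(p)$ nor $\tau(p')$ lies in $[t-\theta,t+2\theta]$. Put $\tilde p=p+\theta x\one\{\tau(p)>t\}$, and define $\tilde p'$ in the same way. Since $\varphi$ is Lipschitz and $F$ is bounded, a change of variables gives
\begin{equation}\label{e:shift}
f(\tilde\omega)-f(\omega)\le C\theta+\iint_{\text{regular}}\varphi(a,a')\,\big[F(\tilde R(\tilde p,\tilde p'))-F(R(p,p'))\big]\,da\,da' .
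\end{equation}
The bracket is always at most $2A$, and it is nonpositive if $R(p,p')>A$.

Suppose that $R(p,p')\le A$ and $\omega,\tilde\omega\in\kE_r$. If $\tau(p)$ and $\tau(p')$ lie on the same side of $t$, then by Lemma~\ref{l:concat}(i) the geodesic survives the surgery, possibly translated. The bracket is then at most $o(1)$. Otherwise $\tau(p)<t<\tau(p')$, by the same lemma. Let $y$ be the first site of $\gamma(p,p')$ with $\tau\ge t$. Let $y'$ be the site following the last one with $\tau<t+\delta$. The part of the geodesic before $y$ survives, and the part after $y'$ is translated by $w$. Hence
\begin{equation}\label{e:surgery}
\tilde R(\tilde p,\tilde p')-R(p,p')\le\tilde R(y,y'+w)-R(y,y')+o(1).
\end{equation}
Since jumps are short, $\tau(y)-t$ and $\tau(y')-t-\delta$ lie in $[0,Cr^{\alpha/2-1}]$.

\smallskip\noindent\emph{Step 2: Upward increments.} Take $\delta=0$. By Proposition~\ref{p:tight}, outside an event of probability $o(1)$ we have $R(y,y')\le\log r$, and thus $|y'-y|\le\T(y,y')\le Cs\log r$. Lemma~\ref{l:rough} then gives $\tilde R(y+w,y'+w)=R(y,y')+o(1)$. By \eqref{e:gap}, the right side of \eqref{e:surgery} is therefore at most
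\[
\tilde R(y+g,\,y+w-g)+o(1),
\]
again outside an event of probability $o(1)$. By Lemma~\ref{l:concat}(i), truncating this cost at $2A$ gives the same result as if only the new frogs could be used. These are independent of $y$. So the positive part of the bracket has $L^q$-norm at most $\|R(0,w-2g)_+\|_q+o(1)$, uniformly over regular pairs. By \eqref{e:light} and \eqref{e:shift},
\[
\|(f(\tilde\omega)-f(\omega))_+\|_q\le c_q\sqrt\theta+C\theta+o(1).
\]
Given $(\tilde\omega_u)_{\tau(u)<t+\theta}$, the conditional expectation of $f(\tilde\omega)-f(\omega)$ is $(M_{t+\theta}-M_t)(\tilde\omega)$. Jensen's inequality gives hypothesis (i).

\smallskip\noindent\emph{Step 3: Downward increments.} Let $\e\in(0,1)$. By Proposition~\ref{p:tight} there is $L$ such that
\[
\P\big(R(p,p')\le A,\ \gamma(p,p')\not\subset LB\big)\le\e
\]
for all $(a,a')$ in the support of $\varphi$. Let $\delta_0$, $\vartheta$ and $\kG$ be given by Lemma~\ref{l:short} for $L$ and $\e$, and put
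\[
Z=2A\,\one_{(\kG\cap\kE_r)^c}+2A\iint\varphi(a,a')\one\{R(p,p')\le A,\ \gamma(p,p')\not\subset LB\}\,da\,da' .
\]
Then $\E Z\le C\e$, and $Z$ does not depend on $t$.

Perform the surgery with $\theta=\vartheta$ and any $\delta\le\delta_0/2$. By Lemma~\ref{l:concat}(i), the subchain from $y$ to $y'$ has time at most $\delta r+o(r)$, so it is $\delta_0$-short. Lemma~\ref{l:short}(i), \eqref{e:shift} and \eqref{e:surgery} yield
\[
f(\tilde\omega)\le f(\omega)+C\e+Z(\omega)+Z(\tilde\omega).
\]
Taking conditional expectations given $(\omega_u)_{\tau(u)<t+\delta}$, we obtain
\[
M_t-M_{t+\delta}\le C\e+\E[Z\mid\kF_{t+\delta}]+\E[Z\mid\kF_t].
\]
By Doob's inequality, with probability at least $1-C\sqrt\e$ the right side is at most $C\sqrt\e$ for all dyadic $t$ and $\delta\le\delta_0/2$. This bound passes to the limit and gives hypothesis (ii).
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:rigid}]
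Let $\zeta=x+y$ and $\eta\in(0,1/4)$. By \eqref{e:par}, $N(\zeta)$ and $N(x+2y)$ are at most $C$. Since $\zeta-2\eta x=(1-4\eta)\zeta+2\eta(x+2y)$, we have $N(\zeta-2\eta x)\le N(\zeta)+C\eta$. Put $z=\zeta-\eta x$. By Proposition~\ref{p:attain}, $R(0,z)\le N(\zeta)+C\eta^\alpha$ with probability bounded below.

Define $f$ by \eqref{e:f}, with $A$ a large constant and $\varphi$ supported in $(-\eta',0)\times(0,\eta')$, where $\eta'<\eta/2$. The triangle inequality and \eqref{e:up} give
\[
\E\big(f-F(R(0,z))\big)_+\le C(\eta')^\alpha,\qquad
\E\big(F(R(-\tfrac\eta2x,\,z+\tfrac\eta2x))-f\big)_+\le C\eta^\alpha .
\]
If $\eta'$ is small, the first bound shows that $f\le N(\zeta)+C\eta^\alpha$ with probability bounded below. Lemma~\ref{l:conc} then gives $\E(f-N(\zeta))_+\le C\eta^\alpha+o(1)$. By the second bound and translation invariance,
\[
\E\big(F(R(0,\zeta))-N(\zeta)\big)_+\le C\eta^\alpha+o(1).
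\]
As $\eta$ is arbitrary, $X(0,\zeta)_+/s\to0$ in probability. Lemma~\ref{l:upper}(i) gives convergence in $L^1$.
\end{proof}

\section{Parallel routes: Proof of Proposition~\ref{p:light}}\label{s:light}

We use a simple moment bound. Let $Z_1,\dots,Z_K\ge0$ be independent, with $K\le q$ and $\|Z_i\|_k\le bk$ for $k=1,\dots,q$. Since $k^k\le e^kk!$, the multinomial expansion gives
\begin{equation}\label{e:multi}
\E\Big(\sum_iZ_i\Big)^q\le q!\,(eb)^q\binom{q+K-1}{K-1}\le(4ebq)^q .
\end{equation}

By \eqref{e:alladm} and Lemma~\ref{l:upper}(i), $c_q$ is finite, and vectors with $\mu(z)=o(n_j)$ do not contribute to it. Passing to subsequences, it is therefore enough to bound $\limsup\|X(0,z)_+\|_q/s$ when $\mu(z)/n_j\to\lambda\in(0,1]$ and $s=\sqrt\lambda\,\bar U(n_j)$.

We use the coordinates of the admissible sequence $(z,s)$. Since $d\ge2$, there is $y$ with $\ell(y)=0$ and $\|y\|=1$. Let $\eta=1/48$, let $2\le K\le q$, and put
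\[
z'=(1-2\eta)z/K,\qquad p_i(a)=\eta(z+ay)+iz'\qquad(0\le i\le K,\ 0\le a\le1).
\]
Then $z-p_K(a)=\eta(z-ay)$, and
\begin{equation}\label{e:routes}
X(0,z)\le X(0,p_0(a))+X(p_K(a),z)+\eta\Delta(z,ay)+\sum_{i=1}^KX(p_{i-1}(a),p_i(a)).
\end{equation}
The third term is at most $Cs$. Since $\mu(z\pm ay)\le3\mu(z)$, the positive parts of the first two terms have total $L^q$-norm at most $(2\sqrt{3\eta}\,c_q+o(1))s=(c_q/2+o(1))s$. We average \eqref{e:routes} over $a$, and set
\[
Y_i=\frac{\sqrt K}s\int_0^1\hat X(p_{i-1}(a),p_i(a))\,da .
\]
Then $\|Y_i\|_k\le c_k+o(1)$ for each $k$. Since $\ell(y)=0$, the variable $Y_i$ depends only on the frogs with $|\tau-\tau(p_i(0))|\le C/K$. So the $Y_i$ split into a bounded number of independent families.

We claim that there are numbers $\e_k(K)$, independent of $z$ and $\lambda$, such that
\begin{equation}\label{e:avg}
\limsup_{j\to\infty}\|Y_i-\E Y_i\|_k\le\e_k(K),\qquad\lim_{K\to\infty}\e_k(K)=0\quad\text{for each }k .
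\end{equation}
Let $B'$ be the unit ball attached to $z'$ by \eqref{e:alladm}. For $w\in B'$ we have $\Delta(z',w)\le Cs/\sqrt K$. By \eqref{e:par},
\[
2\|w\|\le N(z'+w)+N(z'-w)\le C/\sqrt K .
\]
Now apply \eqref{e:up} and Proposition~\ref{p:tight} to $z'$; the constants do not depend on $K$. The geodesic from $p$ to $p+z'$ stays in $p+K^{-1/4}B$, except with a probability that tends to zero as $j\to\infty$ and then $K\to\infty$. If $\eta|a-a'|>2K^{-1/4}$, the regions for $a$ and $a'$ are disjoint. Outside the exceptional events, the two integrands then agree with independent variables. Their normalized fourth moments are bounded, so their covariance tends to zero, and hence so does $\Var Y_i$. Interpolation with higher moments gives \eqref{e:avg}.

Apply \eqref{e:multi} to $(Y_i-\E Y_i)_+$ in each independent family. From \eqref{e:routes}, after absorbing $c_q/2$ into the left side, we get
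\begin{equation}\label{e:rec}
c_q\le C\sqrt K+\frac{Cq}{\sqrt K}\max_{1\le k\le q}\frac{\min(c_k,\e_k(K))}k\qquad(2\le K\le q).
\end{equation}
The choice $K=q$ gives $c_q/q\le Cq^{-1/2}(1+\max_{k\le q}c_k/k)$. Hence $c_k/k$ is bounded, and then $c_q\le C\sqrt q$. Next take $K=\lceil\beta q\rceil$ with $\beta\in(0,1)$ fixed. By \eqref{e:avg} and the bound $c_k\le C\sqrt k$, the maximum in \eqref{e:rec} tends to zero as $q\to\infty$. Thus $\limsup c_q/\sqrt q\le C\sqrt\beta$, and $\beta$ is arbitrary.\qed

\section{Pivotal frogs: Proof of Proposition~\ref{p:lower}}\label{s:pivot}

Write $n=|x|$, $\T=\T(0,x)$ and $J=\lceil n^{\e/7}\rceil$, assuming as we may that $\e<1$. Let $A_{y,i}$ be the event that steps $i+1,i+2,i+3$ of frog $y$ are $e,-e,e$ for some unit vector $e$. We call this pattern a \emph{backtrack}. Let $\omega^{y,i}$ be obtained from $\omega$ by deleting steps $i+1$ and $i+2$ of this frog.

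On $A_{y,i}$, the deletion increases no hitting time. Call $(y,i)$ \emph{pivotal} if $A_{y,i}$ occurs and $\T(\omega^{y,i})<\T(\omega)$. Given $A_{y,i}$, the configuration $\omega^{y,i}$ has law $\P$. Hence
\[
\Cov(\T,\one_{A_{y,i}})=\E\big[(\T(\omega)-\T(\omega^{y,i}))\one_{A_{y,i}}\big]\ge\P((y,i)\text{ is pivotal}).
\]
The sum of $\one_{A_{y,i}}$ over $y\in D$ and $0\le i<J$ has variance at most $J^2\#D$. By the Cauchy--Schwarz inequality, it suffices to prove that
\begin{equation}\label{e:piv}
\sum_{y\in D}\sum_{0\le i<J}\P((y,i)\text{ is pivotal})\ge cn/J^2 .
\end{equation}

Take a geodesic from $0$ to $x$ with the fewest sites. It is \emph{reduced} in the following sense: if $i\ge1$ and $\hit(y_i,y_{i+1})=1$, then frog $y_{i-1}$ does not step to $y_{i+1}$ right after first reaching $y_i$. With probability at least $1/3$, this geodesic lies in $D$, stays within distance $Cn$ of the origin, and has no jump of time above $J$. From now on we consider only chains with no such jump.

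Fix a large $K$, and cut the geodesic into blocks, each stopped as soon as its time reaches $K$. A complete block from $u$ to $u'$ with time $m$ is \emph{useful} if
\begin{itemize}
\item[(A)] one of its frogs completes a backtrack during its jump, or
\item[(B)] $|u'-u|+5\le m\le2K$.
\end{itemize}

\smallskip\noindent\emph{Step 1: There are many useful blocks.} We claim that, for large $K$,
\begin{equation}\label{e:useless}
\sum_{u'}\P(\text{some reduced block from $u$ to $u'$ is not useful})\le1/2 .
\end{equation}
If such a block has $m>2K$, its last jump starts within distance $K$ of $u$, lasts more than $K$ steps, and contains no backtrack. These blocks contribute at most $CK^2e^{-cK}$.

Otherwise $K\le m\le|u'-u|+4$. By symmetry, assume that $u'-u$ lies in the first quadrant. Then at most two of the $m$ steps go west or south. Give weight $1.01$ to a step east or north, and weight $0.01$ to a step west or south. The mean weight of a step is $b=0.51$. The frogs of a chain are distinct, and being reduced costs an independent factor $3/4$ for each jump of time one other than the first jump. So the expected total weight of the reduced chains from $u$ is at most
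\[
\frac b{1-b}\sum_{k\ge0}\Big(\frac b{1-b}-\frac b4\Big)^k<\infty .
\]
Each block under consideration has weight at least $c(1.01)^K$. This proves \eqref{e:useless}.

By the BKR inequality, the probability that $J$ consecutive blocks that are not useful start within distance $Cn$ of the origin is at most $Cn^22^{-J}$. The geodesic has at least $n/(K+J)-1$ complete blocks. So the expected number of useful blocks contained in $D$ is at least $cn/J^2$.

\smallskip\noindent\emph{Step 2: Useful blocks give pivotal pairs.} A block of type (A) contains a pivotal pair, since the deletion shortens its jump by two.

Suppose that a block of type (B) runs from $u$ to $u'$, and let $e$ be the first step of frog $u$. Resample all later steps of this frog. With conditional probability at least $4^{-2K-3}$, they are $-e,e$, followed by a shortest lattice path from $u+e$ to $u'$. The frog then reaches $u'$ by time $|u'-u|+4<m$, so $\T$ strictly decreases. Every new geodesic must therefore jump from $u$ to a site other than $u+e$, and so $(u,0)$ is pivotal in the new configuration. Resampling preserves $\P$, and we conclude that
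\[
\P((u,0)\text{ is pivotal})\ge4^{-2K-3}\,\P(\text{a block of type (B) starts at }u).
\]
Distinct blocks use distinct frogs, so \eqref{e:piv} follows.\qed

\section*{Appendix}

\begin{proof}[\bf Proof of Lemma~\ref{l:mart}]
For a dyadic interval $I$ of length $|I|\le1$, let $O_I=\sup\{M_{t'}-M_t:t\le t'\text{ in }I\}$. Every subinterval with dyadic endpoints is a union of nonoverlapping dyadic intervals, at most two of each length. So (i) gives
\[
\|O_I\|_4\le C\sum_{k\ge0}2^{k/4}(2^{-k}|I|)^{1/2}\le C|I|^{1/2}.
\]
Thus the maximum of $O_I$ over the dyadic intervals of length $2^{-k}$ tends to zero in probability. Together with (ii), this shows that $M$ is almost surely uniformly continuous. It therefore extends to a continuous martingale in its own filtration, and (i) holds for real $t$ and $\theta$.

Let $V_I$ be the increment of $\langle M\rangle$ over $I=[a,b]$, and let $D_t=M_t-\min_{[a,t]}M$. Then $0\le D_t\le O_I$. The minimum moves only when $D_t=0$, so It\^o's formula gives $V_I=D_b^2-2\int_ID\,dM$. Hence
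\[
\|V_I\|_2\le\|O_I\|_4^2+2\|O_I\|_4\|V_I\|_2^{1/2}.
\]
Since $M$ is bounded, $\|V_I\|_2$ is finite, and we get $\|V_I\|_2\le C|I|$. The map $t\mapsto\langle M\rangle_t$ is thus Lipschitz with values in the Hilbert space $L^2(\P)$. It has a derivative $v_t\ge0$ for almost every $t$, and it is the integral of this derivative.

Fix such a $t$. Being also a left derivative, $v_t$ is measurable with respect to the past at time $t$. By the Dambis--Dubins--Schwarz theorem, $M_{t+\theta}-M_t$ is a Brownian motion independent of this past, evaluated at time $\langle M\rangle_{t+\theta}-\langle M\rangle_t$. Therefore $\theta^{-1/2}(M_{t+\theta}-M_t)$ converges in law to $\sqrt{v_t}\,G$ as $\theta\downarrow0$, where $G$ is standard normal and independent of $v_t$. By (i) and Fatou's lemma,
\[
\|\sqrt{v_t}\|_1\,\|G_+\|_q\le\|\sqrt{v_t}\,G_+\|_q\le c_q .
\]
Since $\|G_+\|_q\ge c\sqrt q$ and $c_q=o(\sqrt q)$, we have $v_t=0$. So $\langle M\rangle$ is constant, and so is $M$.
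\end{proof}

\end{document}
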